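# The van Dommelen–Shen singularity for the viscous Prandtl equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Prandtl equations, with viscosity and the no-slip condition, form the singularity discovered numerically by van Dommelen and Shen in 1980. For every analytic outer flow, and for an open dense set of Gevrey profiles, every sufficiently large multiple of the profile produces this singularity. No symmetry is assumed, and the behaviour is stable. The solution converges to an explicit self-similar profile, and the displacement thickness diverges like $(T-t)^{-1/4}$. The main step proves, for these data, the hypothesis on which the formal theory rests: the Lagrangian solution stays smooth up to and including the singular time.

## 1. Introduction

On $\mathbb H=\mathbb T\times[0,\infty)$ consider
$$
u_t+uu_x+vu_y-u_{yy}=U_t+UU_x,\quad u_x+v_y=0,\quad u|_{y=0}=v|_{y=0}=0,\quad u|_{y\to\infty}=U(t,x).\tag{1}
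$$
Van Dommelen and Shen [1] found numerically that solutions break down by ejecting a narrow spike of fluid to $y=\infty$. This is the accepted mechanism of unsteady separation. Its formal Lagrangian description [2, 4] (see also [3, 5]) assumes that the tangential position of a particle remains a smooth function of its label. The singularity occurs when this function acquires a stationary point.

### Previous results

- E and Engquist [6] for $U=0$, and Kukavica, Vicol and Wang [7] for $U\ne0$, proved breakdown for solutions odd in $x$. They use a closed equation on the symmetry axis and do not describe the singularity.
- Collot, Ghoul and Masmoudi [8] described blow-up for the model $u_t+uu_x=u_{yy}$ in a symmetry class, as a step towards (1).
- Collot, Ghoul, Ibrahim and Masmoudi [9] described blow-up of the axis equation of (1), and extended it analytically to $|x|\lesssim(T-t)^{7/4}$. This is a different singularity, and an earlier one off the axis is not excluded. See [11] for a recent analogue for the inviscid primitive equations.
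- Collot, Ghoul and Masmoudi [10] proved that the van Dommelen–Shen singularity is generic for the *inviscid* Prandtl system. There the Lagrangian equation is an ODE, so its regularity is automatic.

Steady separation, a different phenomenon, is treated in [12, 13]. To my knowledge, no solution of the viscous system (1) was known to form the van Dommelen–Shen singularity.

### The result

Prandtl's system is linearly ill-posed in Sobolev spaces [14] and locally well-posed in Gevrey classes [15], so we use Gevrey data. Fix $R>0$. Let $\mathcal G$ be the Banach space of smooth $g$ on $\mathbb H$ with $g(x,0)=0$ and
$$
\sup_\alpha\ R^{-|\alpha|}(|\alpha|!)^{-3/2}\|e^y\partial^\alpha g\|_\infty<\infty .
$$
Call $\bar u\in\mathcal G$ **nondegenerate** if the following hold.

1. On $Z=\{y>0:\bar u_y=0\}$, the function $\bar u_x$ has a negative minimum $-1/\bar T$, attained at a single point $z_0$.
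2. At $z_0$ we have $\bar u\neq0$ and $\bar u_{yy}\ne0$, and the second derivative of $\bar u_x$ along the curve $Z$ is positive.

An example is $\bar u=-(2+\sin x)ye^{-2y}$.

Let $\Psi$ be the Burgers profile, defined by $\Psi(r)+\Psi(r)^3=-r$. Define
$$
\Theta(\mathcal X,\mathcal Y)=\Psi(\mathcal X-\beta^2)\quad\text{where}\quad
\mathcal Y=\int_{-\infty}^{\beta}\frac{d\beta'}{1+3\Psi(\mathcal X-\beta'^2)^2}.
$$
Its domain is $0<\mathcal Y<H(\mathcal X)$, where $H(\mathcal X)$ is the same integral over $\mathbb R$. Up to scaling, $\Theta$ is the van Dommelen–Shen profile in the form given in [10].

**Theorem.** *The nondegenerate functions are open and dense in $\mathcal G$. Let $\bar u$ be nondegenerate, and let $U$ be real-analytic on $[0,1]\times\mathbb T$. There are a neighbourhood $\mathcal N$ of $\bar u$ and a number $A_0$ such that, for all $g\in\mathcal N$ and $A\ge A_0$, system (1) with datum*
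$$u(0,x,y)=U(0,x)(1-e^{-y})+A\,g(x,y)$$
*has a classical solution on an interval $[0,T)$, $T<1$, with the following properties. Write $s=T-t$.*

**(i) Lagrangian regularity.** *The tangential position $x(t,\xi,\eta)$ of the particle starting at $(\xi,\eta)$ is $C^\infty$ on $[0,T]\times\{\eta>0\}$. Its gradient in $(\xi,\eta)$ is nonzero for $t<T$, and vanishes at exactly one label $z_*$ at time $T$.*

**(ii) Self-similarity.** *Put $x_*(t)=x(t,z_*)$ and $u_*=\dot x_*(T)$. There are $\kappa\ne0$ and $\Lambda>0$ such that, as $t\uparrow T$,*
$$
\frac{u\big(t,\;x_*(t)+\kappa s^{3/2}\mathcal X,\;\Lambda s^{-1/4}\mathcal Y\big)-u_*}{\kappa s^{1/2}}\longrightarrow\Theta(\mathcal X,\mathcal Y)\quad\text{in }C^\infty_{\rm loc}\{0<\mathcal Y<H(\mathcal X)\}.
$$

**(iii) Separation.** *Along the path of $z_*$ we have $y\sim\frac12\Lambda H(0)s^{-1/4}$, $u_x\sim-1/s$ and $u_y\to0$. Locally uniformly in $\mathcal X$,*
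$$
s^{1/4}\int_0^\infty(U-u)\big(t,x_*(t)+\kappa s^{3/2}\mathcal X,y\big)\,dy\longrightarrow\Lambda\big(U(T,x_*(T))-u_*\big)H(\mathcal X)\neq0 .
$$

**(iv) Regularity elsewhere.** *Both $u$ and $u_y$ stay bounded. The solution extends smoothly to $t=T$ for $x\ne x_*(T)$, and for all $x$ in a strip along the wall.*

Here "classical" means that $u$ is continuous on $[0,T)\times\mathbb H$ and smooth up to the wall for $t>0$. The solution is unique in the Lagrangian Gevrey class specified in Section 6. The integral in (iii) is $U$ times the displacement thickness. The theorem covers the outer flow $U=\sin x$ of [1], but it is a large-data result and does not cover the impulsively started datum computed there.

### The idea

After rescaling, the viscosity is $\nu=1/A$. Up to the pressure, the Lagrangian system is $x_t=u$, $u_t=\nu D^2u$, where $D=x_\xi\partial_\eta-x_\eta\partial_\xi$. There are two losses.

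First, the coefficients of $D$ cost one derivative. This gives a growth rate $\nu^{1/3}k^{2/3}$ at frequency $k$, which Gevrey-$3/2$ regularity can absorb. Gaining from a second time integration in this way is in the spirit of [15].

Second, the flow of $D$ stretches frequencies. Commuting $n$ derivatives with $\nu D^2$ costs a rate $\nu n^2$, which no shrinking Gevrey radius absorbs. We cancel this loss by measuring $\nabla^nu$ against $|\nabla x|^n$. That weight degenerates at the singularity, but the $n$-th derivative needs it only down to $|\nabla x|\approx1/n$. Truncating it there gives estimates that survive at time $T$, where they become Gevrey-3 bounds.

At the wall we use conormal derivatives, as in [16].

## 2. Setting and geometry

Put $\nu=1/A$, and replace $u,v,U$ by $\nu u(\nu t,\cdot)$, $\nu v(\nu t,\cdot)$, $\nu U(\nu t,\cdot)$. The viscosity becomes $\nu$. The forcing becomes $\nu\Pi(t,x)$, where $\Pi$ is holomorphic in $x$ on a fixed strip and bounded there uniformly in $\nu$. All times below lie in $[0,\bar T+1]$, and we assume $\nu(\bar T+1)\le1/4$.

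We first solve the Lagrangian system of [1]:
$$x_t=u,\qquad x(0)=\xi,\tag{2}$$
$$u_t=\nu D^2u+\nu\Pi(t,x),\qquad u|_{\eta=0}=0,\qquad u(0)=u_0:=g+U(0,\xi)(1-e^{-\eta}).\tag{3}$$
Write $X=x-\xi$ and $\omega=Du$. The field $D$ is divergence free for $d\xi\,d\eta$.

**Coordinates.** Set
$$\eta=\log(1+e^\zeta),\qquad\phi=\frac{d\eta}{d\zeta}=1-e^{-\eta},\qquad m=\frac1\phi=1+e^{-\zeta}.$$
Then $\partial_\zeta^jm=(-1)^je^{-\eta}m$ for $j\ge1$. Let $(\xi_0,\zeta_0)$ be the coordinates of $z_0$, and define $z=(z_1,z_2)$ by
$$\xi=\xi_0+\bar Tz_1,\qquad \zeta=\zeta_0+cz_1+z_2/\bar T,$$
with $c$ chosen so that $\partial_1$ is tangent to $Z$ at $z_0$. At $z_0$,
$$\nabla\bar u=(-1,0),\qquad\partial_{11}\bar u=\partial_{12}\bar u=0,\qquad\partial_{22}\bar u\ne0.\tag{4}$$

From now on $\nabla=\nabla_z$. Tensors carry the Hilbert–Schmidt norm, and $\odot$ is the symmetrised product, so $|S\odot F|\le|S||F|$. With $J$ the rotation by $\pi/2$,
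$$D=m\,b\cdot\nabla,\qquad b=J\nabla x,\qquad\tau(t):=\inf_z|b(t,z)|.$$

**Constants.** $C_0$ denotes constants depending only on $\bar u$, $R$ and the original outer flow. Constants $C$ and $C_n$ may also depend on the numbers $K,E_*$ fixed below; only $C_n$ depends on $n$. In Sections 2–5 none depends on $\nu$, on $g\in\mathcal N$, on the time interval, or on the parameters $\ell,\varepsilon$ introduced below.

The quotient $u_0/\phi$ is uniformly Gevrey-$3/2$, and $|\partial_\zeta^j\phi|\le C_0^jj!\,\phi$. Gevrey classes are stable under products and composition, so
$$|\nabla^nu_0|\le C_0^{n+1}(n!)^{3/2}\phi.\tag{5}$$

We will work with maps satisfying
$$x(0)=\xi,\qquad|\nabla^j(x_t-\bar u)|\le\delta_0\quad(0\le j\le4).\tag{G}$$

**Lemma 1.** *There are $\delta_0,\tau_0,L>0$ with the following property. Suppose (G) holds and $\tau>0$ on $[0,t_1]$. Then $t_1\le\bar T+\frac12$, $|\dot\tau|\le C_0$, and $\dot\tau\le-0.9$ almost everywhere on $\{\tau<\tau_0\}$. Moreover, for $j\ge1$,*
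$$
L-\frac32\,\frac{\dot\tau}{\tau+1/j}+\frac{\partial_t|b|}{|b|+1/j}\ge\frac1{4(\tau+1/j)}.\tag{6}
$$

*Proof.* Let $\bar x=\xi+t\bar u$. For $t\le\bar T$, its gradient vanishes only at $(\bar T,z_0)$. Also $\bar x_\xi\to1$ at the wall and at infinity. Choose a small open rectangle $Q$ about $z_0$ in the variables $(\xi,\eta)$, then $t_*<1/2$, then $\delta_0$ and $\tau_0$. By (4) and nondegeneracy, we can arrange the following on $Q$ for $|t-\bar T|\le t_*$.

- We have $|\nabla x_t+(1,0)|\le0.01$, $\partial_{22}x\ne0$ and $|\partial_{12}x|\le0.01|\partial_{22}x|$.
- The set $\{x_\eta=0\}$ is a graph $\eta=\gamma(t,\xi)$ across $Q$.
- The function $h(t,\xi)=x(t,\xi,\gamma(t,\xi))$ has $h'''>0$, and $h'>0$ at both endpoints. Also $h'(\bar T+t_*,\xi_0)<0$.

We can also arrange $|b|>\tau_0$ at all other points with $t\le\bar T+t_*$.

A zero of $h'$ is a zero of $b$. Hence $\tau>0$ forces $h'>0$, and so $t_1<\bar T+t_*$. The bound $|\partial_tb|\le C_0$ gives $|\dot\tau|\le C_0$.

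Suppose $\tau(t)<\tau_0$. Then the infimum is attained at some $z\in Q$. There $\partial_2|b|^2=0$, so $|\partial_2x|\le0.01|\partial_1x|$. On the vertical segment from $z$ to the graph, $\partial_1x$ changes by at most $0.01|\partial_2x(z)|$, and it ends at $\bar Th'>0$. Thus $\partial_1x(z)>0$. If $\tau$ is differentiable at $t$, it follows that
$$\dot\tau=\partial_t|b|(t,z)=\frac{\nabla x\cdot\nabla x_t}{|\nabla x|}\le-0.9.$$

If $\tau<\tau_0$ and $|b|\le\tau_0$, then (6) follows from $|\partial_tb|\le1.1$ and $\frac32(0.9)-1.1=\frac14$. In the other cases the unfavourable terms are $O(1/\tau_0)$, and a large $L$ absorbs them. ∎

## 3. Estimates of finite order

Let $\mathcal C$ be the class of functions with $|\nabla^nf|\le C_n\phi$ for every $n\ge0$. "Bounded in $\mathcal C$" means that the $C_n$ are uniform in the sense fixed above. If $X,f\in\mathcal C$, then
$$m|\nabla^{n+2}x|+|\nabla^nDf|+\phi|\nabla^nD^2f|\le C_n.\tag{7}$$

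For $\ell\ge0$ define
$$
w_\ell=\frac{e^{-|\eta-\ell|}}{\phi+\sqrt\nu},\qquad\|f\|_\ell^2=\int|f|^2w_\ell^2\,d\xi\,d\eta,\qquad\|f\|_*^2=\sup_\ell\int\|f\|_\ell^2\,dt,
$$
where the time integral is over the interval under consideration. Then
$$\|\phi\|_\ell\le C_0,\qquad\|1\|_\ell\le C_0\nu^{-1/4},\qquad|Dw_\ell|\le C\nu^{-1/2}w_\ell.\tag{8}$$

If $X\in\mathcal C$, then $Dm=-m^2+O(m)$. Multiplying by $(w_\ell f)^2$ and integrating by parts gives Hardy's inequality, for $f$ vanishing at the wall:
$$\|mf\|_\ell\le2\|Df\|_\ell+C\nu^{-1/2}\|f\|_\ell.\tag{9}$$

Next, $dz=m\,d\xi\,d\eta$ and $m=(1+\sqrt\nu\,m)/(\phi+\sqrt\nu)$. Sobolev's inequality on a $z$-ball of radius $r\le1$ therefore gives, when $|\ell-\eta(z)|\le1$,
$$|f(z)|\le C_0r^{-1}\phi(z)^{1/2}\sum_{i\le2}\big\|\mathbf 1_{B(z,r)}(1+\sqrt\nu\,m)\nabla^if\big\|_\ell.\tag{10}$$

We extend $u$ by $u_0$ to negative times.

**Lemma 2.** *Let $u$ solve (3), and suppose that for all $n$*
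$$\sup_{\ell,t}\|\nabla^nu\|_\ell+\sqrt\nu\,\|m\nabla^nu\|_*\le C_n.\tag{11}$$
*Assume either that $X$ is bounded in $\mathcal C$, or that $X(t)=\int_0^tu(t'-\varepsilon)\,dt'$ with $\varepsilon\geq 0$. Then $u$ is bounded in $\mathcal C$.*

*Proof.* We first record a bound for the Dirichlet heat semigroup. If $|a|\le1$, $0<s\le1/4$, and $|\nabla^jf|\le\phi^a$ for $j\le n$, then
$$|\nabla^ne^{s\partial_\eta^2}f|\le C_n\phi\,(\phi+\sqrt s)^{a-1}.\tag{12}$$
Since $\partial_\xi$ commutes with the semigroup, it suffices to estimate $\phi^i\partial_\eta^i$. The $i$-th derivative of the kernel is bounded by
$$C_is^{-(i+1)/2}\min(1,\eta'/\sqrt s)\,e^{-(\eta-\eta')^2/8s}.$$
For $\phi(\eta)\le\sqrt s$ this gives $|\partial_\eta^ie^{s\partial_\eta^2}f|\le C_is^{(a-i)/2}$. That suffices for $i\ge1$, and the case $i=0$ follows by integration from the wall. For $\phi(\eta)\ge\sqrt s$, split $f$ with a smooth cutoff to $|\eta'-\eta|\le\phi(\eta)/2$. Put the derivatives on $f$ in the near part and on the kernel in the far part. Both parts are $O(\phi^{a-i})$. This proves (12).

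Say that $P(\beta,p)$ holds if every $\phi^{-\beta}\nabla^nu$ is uniformly bounded in $L^p_tL^\infty_z$. By (10) and (11), $P(\frac12,2)$ holds: use $\ell=0$ for $\eta\le1$, and the supremum in time for $\eta\ge1$.

Suppose $P(\beta,p)$ holds with $\frac12\le\beta\le1$. Under either assumption on $X$, we have $|\nabla^nX|\le C_n\phi^\beta$. Write $u_t-\nu u_{\eta\eta}=\nu f$. Since $D-\partial_\eta=m(X_\xi\partial_\zeta-X_\zeta\partial_\xi)$, every $\phi^{2-2\beta}\nabla^nf$ is bounded in $L^p_tL_z^\infty$.

Put $\beta'=\min(1,\beta+\frac14)$ and $a=\beta'-\frac74$, so that $-1\le a\le2\beta-2$. By (12), the time kernel in Duhamel's formula is bounded by a constant times
$$\nu\phi\,(\phi+\sqrt{\nu t})^{\beta'-11/4}\le\phi^{\beta'}t^{-7/8}.$$
The initial term is $O(\phi)$, by (12) with $a=1$.

Duhamel's formula is valid here. Indeed, the difference of its two sides solves the heat equation with zero datum and is $O(\phi^{1/2})$ in $L^2_t$. Its odd extension is therefore a solution on the line, and vanishes.

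Young's inequality now gives $P(\beta',p')$ with $1/p'=1/p-1/10$. Five iterations give $P(1,\infty)$. ∎

Let $M_{ik}=\partial_ib_k$. For any matrix $M$, let $M^{[n]}$ denote the sum of its actions on the $n$ slots of a tensor. Expand $\nabla^n(mb\cdot\nabla f)$, and separate the terms in which $b$ is not differentiated. This gives
$$
\nabla^nDf=D\nabla^nf+mM^{[n]}\nabla^nf+\sum_{j=1}^n\binom nj\frac{\nabla^jm}m\odot D\nabla^{n-j}f+\mathcal R_nf,\tag{13}
$$
$$
|\mathcal R_nf|\le m\sum_{j=2}^n\binom njB_j|\nabla^{n+1-j}f|,\qquad B_j=\sum_{i=1}^j\binom jiC_0^{j-i}|\nabla^{i+1}x|.\tag{14}
$$

**Lemma 3.** *Let $X$ be given and bounded in $\mathcal C$. Then the linear problem (3) has a unique solution in $\mathcal C$. It is bounded in $\mathcal C$, and*
$$|\nabla^n(u-u_0)|\le C_n\sqrt\nu.\tag{15}$$

*Proof.* By (7), the coefficients $mM$ and $mB_j$ are bounded. So are $\nabla^jm/m$ and $D(\nabla^jm/m)$. Thus (13) gives
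$$\nabla^n\omega=D\nabla^nu+O\Big(\sum_{j<n}|D\nabla^ju|+\sum_{j\le n}|\nabla^ju|\Big),$$
$$\nabla^nD\omega=D\Big(\sum_{j=0}^n\binom nj\frac{\nabla^jm}m\odot\nabla^{n-j}\omega\Big)+O\Big(\sum_{j\le n}|\nabla^j\omega|\Big).$$
Differentiate (3), test with $w_\ell^2\nabla^nu$, and use (8):
$$
\frac d{dt}\|\nabla^nu\|_\ell^2+\nu\|D\nabla^nu\|_\ell^2\le C_n\Big(1+\sum_{j\le n}\|\nabla^ju\|_\ell^2+\nu\sum_{j<n}\|D\nabla^ju\|_\ell^2\Big).
$$
Induction on $n$, Gronwall's lemma and (9) give (11).

To construct the solution, add $\mu(\partial_\xi^2+\partial_\eta^2)u$ to the right side of (3), with $0<\mu\le\nu$. The problem is then uniformly parabolic and in divergence form, and its coefficients have bounded $z$-derivatives of all orders. It has a variational solution in the space with weight $w_0$. Difference quotients along $\partial_\xi$ and $\phi\partial_\eta$ preserve the boundary condition, and show that every $\nabla^nu$ lies in the weighted space $L^2_tH^1_0$.

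The estimate above is uniform in $\mu$, once the additional dissipation is included. Indeed, $\partial_\xi$ commutes with $\nabla$, and $\partial_\eta$ is the operator $D$ for $X=0$. Let $\mu\to0$ and apply Lemma 2.

The case $n=0$ of the energy estimate, applied to a difference, gives uniqueness. Finally, (3) and (7) give $|\nabla^n(u-u_0)|\le C_n\min(\phi,\nu m)\le C_n\sqrt\nu$. ∎

## 4. The weights

In this section (G) holds, $\tau>0$, and $X$ is bounded in $\mathcal C$. For a large constant $K$, define
$$
\lambda_j=\frac j{\tau+1/j},\qquad k_j=Ke^{Lt}\lambda_j^{3/2}\Big(|b|+\frac1j\Big),\qquad W_n=\prod_{j=1}^nk_j^{-1},
$$
with $\lambda_0=W_0=1$. Since $\tau\le|b|\le C_0$, for $1\le j\le n$ we have
$$
j/C_0\le\lambda_j\le j^2,\qquad\lambda_n\le(1+j)^2\lambda_{n-j},\qquad Kj\sqrt{\lambda_j}\le k_j\le C\lambda_j^{3/2}.\tag{16}
$$

The left side of (6) is $\partial_t\log k_j$. Summing over $j\le n$ and keeping the terms with $j\ge n/2$ gives
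$$\partial_tW_n\le-\tfrac1{16}\lambda_nW_n\qquad(n\ge1).\tag{17}$$
Because $|b|\ge\tau$, the ratio $k_j/j^{3/2}$ is nondecreasing in $j$. Hence
$$W_n\le\binom nj^{-3/2}W_jW_{n-j}.\tag{18}$$
Direct differentiation and (7) give
$$|\nabla\log W_n|\le C_0n^2,\qquad|D\log W_n|\le Cn.\tag{19}$$
Finally, $\binom njW_n/W_{n-j}\le\prod_{n-j<i\le n}(i/k_i)$. By (16), for $1\le j\le n$,
$$\binom njC_0^j\frac{W_n}{W_{n-j}}\le\delta^j\frac{\sqrt{\lambda_n}}n\le\delta^j.\tag{20}$$
Here $\delta=C_0'/K$, with $C_0'$ a sufficiently large constant of type $C_0$. We take $K$ large enough that $\delta\le1/2$.

The next lemma is the key cancellation. The commutator of size $n$ in (13) is replaced by one of size $\sqrt{\lambda_n}$, whose square matches the damping in (17).

**Lemma 4.** *There are operators $\mathcal D_n$ on symmetric $n$-tensors, with $\mathcal D_n-D$ pointwise skew-symmetric and of size at most $Cn$, and tensors $S_{n,j}$ with $|S_{n,j}|\le\delta^j$, such that the following holds. For any smooth $f$, put $F_j=W_j\nabla^jf$. Then*
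$$
W_n\nabla^nDf=\mathcal D_nF_n+\sum_{j=1}^nS_{n,j}\odot\mathcal D_{n-j}F_{n-j}+W_n\mathcal R_nf+\mathrm{Err},\tag{21}
$$
$$
W_n\nabla^nDf=\mathcal D_n\Big(F_n+\sum_{j=1}^nS_{n,j}\odot F_{n-j}\Big)+W_n\mathcal R_nf+\mathrm{Err}',\tag{22}
$$
*where $|\mathrm{Err}|+|\mathrm{Err}'|\le C\sqrt{\lambda_n}\sum_{j=0}^n\delta^j|F_{n-j}|$.*

*Proof.* Let $N=\nabla x/|b|$ and $e=JN=b/|b|$. Put $s_1=-N\cdot MN$ and $s_2=-e\cdot MN$. The matrix $M+s_1I+s_2J$ annihilates $N$, so
$$M+s_1I+s_2J=\mathbf a\otimes e$$
for a vector $\mathbf a$ that is linear in $\nabla^2x$ and polynomial in $N$.

Differentiating $b\cdot\nabla x=0$ gives $(b\cdot\nabla)\nabla x=-M\nabla x$. Hence $D|b|=ms_1|b|$ and $DN=ms_2e$. By (G) and (7), $|\mathbf a|\le C_0$ and $|D\mathbf a|\le C$.

Put $d_n=\frac1n\sum_{j=1}^n(|b|+1/j)^{-1}$. Then $D\log W_n=-mnd_n|b|s_1$. Since $I^{[n]}=n$,
$$W_n\big(D\nabla^nf+mM^{[n]}\nabla^nf\big)=DF_n+m\big(M+d_n|b|s_1I\big)^{[n]}F_n.$$
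We split the matrix on the right as
$$M+d_n|b|s_1I=-d_n|b|s_2J+(1-d_n|b|)M+d_n\,\mathbf a\otimes b.$$

The first part is skew. We define $\mathcal D_n=D-md_n|b|s_2J^{[n]}$ and $\mathcal D_0=D$.

The second part belongs to the error, because
$$n(1-d_n|b|)=\sum_{j\le n}\frac1{1+j|b|}\le\sum_{j\le n}\frac1{\sqrt{j(\tau+1/n)}}\le2\sqrt{\lambda_n}.$$

The third part contributes $W_nnd_n\,\mathbf a\odot D\nabla^{n-1}f$. Together with the sum in (13), it gives $\sum_jS_{n,j}\odot W_{n-j}D\nabla^{n-j}f$, where
$$S_{n,j}=\frac{W_n}{W_{n-j}}\Big[\binom nj\frac{\nabla^jm}m+\mathbf 1_{j=1}\,nd_n\mathbf a\Big].$$
Now use $nd_n\le\lambda_n$, $|Dd_n|\le Cd_n$, (16), (19) and (20). After enlarging $C_0'$,
$$|S_{n,j}|\le\delta^j\sqrt{\lambda_n}/n,\qquad|DS_{n,j}|\le C\delta^j\sqrt{\lambda_n}.$$
Moving $D$ across $W_{n-j}$ or $S_{n,j}$, or replacing it by $\mathcal D_{n-j}$ or $\mathcal D_n$, costs at most $(Cn|S_{n,j}|+|DS_{n,j}|)|F_{n-j}|$. This proves both identities. ∎

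## 5. The main estimate

For $0<\varepsilon\le1/2$, replace (2) by the delayed equation
$$x_t(t)=u(t-\varepsilon),\qquad x(0)=\xi.\tag{23}$$
By Lemma 3, applied successively on $[0,\varepsilon],[0,2\varepsilon],\dots$, the system (3), (23) has a solution with $X,u\in\mathcal C$ on $[0,\bar T+1]$. We need bounds independent of $\varepsilon$. Set
$$V_n=W_n\nabla^nu,\qquad G_n=\mathcal D_nV_n,\qquad\Omega_n=W_n\nabla^n\omega,$$
$$
\mathcal E_n=\sup_{\ell,t}\|V_n\|_\ell+\|\sqrt{\lambda_n}\,V_n\|_*+\sqrt\nu\,\big(\|G_n\|_*+\|\Omega_n\|_*+\|mV_n\|_*\big).
$$
By (5), (8) and (16), $I_0:=\sup_{n,\ell}\|V_n(0)\|_\ell\le C_0$ for all large $K$.

**Proposition 5.** *There are $K,E_*,\mathcal N,\nu_0$ such that the following holds for $\nu\le\nu_0$ and every $\varepsilon$. On any interval $[0,t_1]$ where $\tau>0$, condition (G) holds, $X$ and $u$ are bounded in $\mathcal C$, and $\mathcal E_n\le E_*$ for all $n$. Moreover $W_n|\nabla^nx|\le Cn^8$ for $n\ge1$.*

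*Proof.* Choose $K$ so that $\delta$ is below a small absolute constant. Choose $E_*$ to be a large constant of type $C_0$. We then choose an integer $n_0$, and finally $\nu_0$.

We argue by induction in time. Assume that (G) and all the bounds $\mathcal E_n\le E_*$ hold on $[0,t_0]$; this is true for $t_0=0$. We prove them on $[0,t_1]$ whenever $t_1\le t_0+\varepsilon$ and $\tau>0$ there.

**Step 1: low orders.** We have $W_n\ge1/C_n$, so (11) holds on $[0,t_0]$. By Lemma 2, $u$ is bounded in $\mathcal C$ there. By (23), $X$ is bounded in $\mathcal C$ on $[0,t_1]$. By Lemma 3, so is $u$, and (15) holds. These bounds come from $K$ and $E_*$ alone, so they do not deteriorate during the induction.

For $\mathcal N$ and $\nu$ small, (15) gives (G) on $[0,t_1]$. Section 4 therefore applies.

For $n\ge1$, (17) gives $\int\lambda_nW_n^2\,dt\le8W_n(0)^2$. Also $V_n=W_n\nabla^nu_0+O(C_n\sqrt\nu)$, while $G_n$, $\Omega_n$ and $mV_n$ are $O(C_n)$. Hence (8) gives
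$$\mathcal E_n\le C_0I_0+C_n\nu^{1/4}\quad\text{on }[0,t_1],\qquad n\ge0.\tag{24}$$
In particular, every $\mathcal E_n$ is finite.

**Step 2: the coefficients.** Put $X_n=W_n|\nabla^nx|$. We claim that on $[0,t_1]$
$$X_n\le Cn^8\quad(n\ge1),\qquad\|\lambda_n^{3/2}X_n\|_*\le C\quad(n\ge2).\tag{25}$$
For bounded $n$ this follows from Step 1. We may therefore assume $n\geq 2$ is so large that $|\dot\lambda_n|=|\dot\tau|\lambda_n^2/n\le\lambda_n^2/32$.

By (19), $W_n$ varies by a bounded factor on balls of radius $n^{-2}$. Since $k_j\le Cj^3$, inequality (10) gives
$$|V_n(t,z)|\le Cn^8\sum_{i\le2}\|(1+\sqrt\nu\,m)V_{n+i}(t)\|_{\eta(z)}.$$
Integrate this over $[0,t_0]$. Since $W_n$ decreases in time, (23) and (5) give the first bound in (25).

For the second bound, (17) and (23) give
$$\partial_t(\lambda_nX_n)+\tfrac1{32}\lambda_n^2X_n\le\lambda_nW_n|\nabla^nu(t-\varepsilon)|.$$
Multiply by $\lambda_nX_n$ and integrate. Since $X_n(0)=0$ and $\lambda_nW_n^2$ decreases in time, at each $z$ we get
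$$
\int_0^{t_1}\lambda_n^3X_n^2\,dt\le32^2\int_0^{t_1}\lambda_nW_n^2|\nabla^nu(t-\varepsilon)|^2dt\le32^2\Big(8|V_n(0)|^2+\int_0^{t_0}\lambda_n|V_n|^2dt\Big).
$$
This proves (25).

We have $W_i|\nabla^{i+1}x|=k_{i+1}X_{i+1}\le C\lambda_{i+1}^{3/2}X_{i+1}$. So (20) and (25) imply
$$W_jB_j\le Cj^{11},\qquad\|W_jB_j\|_*\le C.\tag{26}$$

**Step 3: the pressure.** Put $\bar X_0=1$ and $\bar X_n=1+\max_{1\le j\le n}X_j$. For an integer $q\ne0$, put
$$e_n=W_n|\nabla^ne^{iqx}|,\qquad \Gamma_n=\max_{0\le j\le n}e_j/\bar X_j.$$
Leibniz's rule and (18) give
$$e_n\le|q|\sum_{j=1}^n\frac jn\binom nj^{-1/2}X_je_{n-j}.$$
Use (25) on the factor with the smaller index, and use $\binom nj\ge2^{j-1}n/j$ for $1\le j\le n/2$. With $q'=C|q|\ge2$, we find
$$\Gamma_n\le\max\big(\Gamma_{n-1},\ q'n^{-3/2}\Gamma_{n-1},\ q'n^{-1/2}\Gamma_{\lfloor n/2\rfloor},\ q'\big).$$
Thus $\Gamma_n$ grows by at most a factor $q'$ per step until $n\ge q'^{2/3}$. It then grows by at most a factor $q'$ per dyadic block until $n\ge q'^2$. After that, $\max(\Gamma_n,q')$ is constant. Therefore $\sup_n\Gamma_n\le\exp(Cq'^{2/3}\log q')$.

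The Fourier coefficients of $\Pi$ decay exponentially. Summing over $q$ gives
$$W_n|\nabla^n(\Pi\circ x)|\le C\bar X_n\le C\Big(1+\sum_{j\ge2}X_j\Big).$$
By (25), $\|X_j\|_*\le Cj^{-3/2}$ for $j\geq2$. Hence
$$\|W_n\nabla^n(\Pi\circ x)\|_*\le C\nu^{-1/4}.\tag{27}$$

**Step 4: the remainders.** We now argue by induction on $n$, on the interval $[0,t_1]$. Let $n>n_0\ge100$, and assume $\mathcal E_j\le E_*$ for $j<n$. Write $\theta$ for any quantity bounded by $C(\sqrt\nu+n^{-1/2})$.

Split (14) into three ranges.

- For $2\le j<40$, use $mB_j\le C$ and $\binom njW_n/W_{n+1-j}\le Cn/\sqrt{\lambda_n}\le C\sqrt{\lambda_n}$.
- For $40\le j\le n-40$, use (18), the first bound in (26), $k_{n+1-j}\le Cn^3$, and $\binom nj^{-1/2}\le Cn^{-20}$.
- For $j>n-40$, use $\binom njW_n\le W_j$, which follows from (20).

We obtain
$$
W_n|\mathcal R_nf|\le C\sqrt{\lambda_n}\sum_{i=1}^{40}|F_{n-i}|+Cn^{-6}\sum_{i<n}m|F_i|+\sum_{i=0}^{40}m|\nabla^{i+1}f|\,W_{n-i}B_{n-i}.
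$$
For $f=u$, use $m|\nabla^{i+1}u|\le C$ in the last sum. For $f=\omega$, use $|\nabla^{i+1}\omega|\le C$, and place the factors $m$ and $\sqrt{\lambda_n}$ on the test function $V_n$. With (16) and (26), this gives
$$\sqrt\nu\,\|W_n\mathcal R_nu\|_*\le\theta,\qquad\nu\int\big|\langle W_n\mathcal R_n\omega,V_n\rangle_\ell\big|\,dt\le\theta\mathcal E_n.\tag{28}$$

**Step 5: the energy.** Put $\widetilde\Omega_n=\Omega_n+\sum_{j\ge1}S_{n,j}\odot\Omega_{n-j}$. Apply (21) with $f=u$. By (16), (28) and the induction hypothesis,
$$\sqrt\nu\,\max\big(\|\Omega_n-G_n\|_*,\ \|\widetilde\Omega_n-G_n\|_*\big)\le4\delta E_*+\theta(1+\mathcal E_n).\tag{29}$$
Since $\mathcal D_n-D$ is skew, $\big|D|V_n|\big|\le|G_n|$. Also $\|V_n\|_*\le C_0n^{-1/2}\mathcal E_n$. Thus (9) gives
$$\sqrt\nu\,\|mV_n\|_*\le2\sqrt\nu\,\|G_n\|_*+\theta\mathcal E_n.\tag{30}$$

By (3), and (22) with $f=\omega$,
$$\partial_tV_n=(\partial_t\log W_n)V_n+\nu\mathcal D_n\widetilde\Omega_n+\nu W_n\mathcal R_n\omega+\nu\,\mathrm{Err}'+\nu W_n\nabla^n(\Pi\circ x).$$
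Test this with $w_\ell^2V_n$. There is no boundary term, because $V_n=O(\phi)$ and $\widetilde\Omega_n$ is bounded. Hence
$$\langle\mathcal D_n\widetilde\Omega_n,V_n\rangle_\ell=-\|G_n\|_\ell^2-\langle\widetilde\Omega_n-G_n,G_n\rangle_\ell-2\langle\widetilde\Omega_n,(D\log w_\ell)V_n\rangle_\ell.$$
After multiplication by $\nu$ and integration in time, the terms are bounded as follows.

- The term containing $\widetilde\Omega_n-G_n$ is controlled by (29).
- The term containing $D\log w_\ell$ is at most $C\sqrt\nu\,\|\widetilde\Omega_n\|_*\|V_n\|_*\le\theta(1+\mathcal E_n^2)$.
- The term containing $\mathrm{Err}'$ is at most $C\nu\sum_j\delta^j\|\Omega_{n-j}\|_*\|\sqrt{\lambda_n}V_n\|_*\le\theta(1+\mathcal E_n^2)$.
- The remainder and the pressure contribute at most $\theta\mathcal E_n$, by (28) and (27).

Using (17), we conclude that
$$
\tfrac12\|V_n(t)\|_\ell^2+\int_0^t\Big(\tfrac1{16}\lambda_n\|V_n\|_\ell^2+\nu\|G_n\|_\ell^2\Big)dt'\le\tfrac12I_0^2+4\delta E_*\mathcal E_n+\theta(1+\mathcal E_n^2).
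$$
Combining this with (29) and (30) gives
$$\mathcal E_n^2\le c\,\big(I_0^2+\delta E_*\mathcal E_n+\delta^2E_*^2\big)+\theta(1+\mathcal E_n^2),$$
where $c$ is an absolute constant. By the choice of $\delta$ and $E_*$, this implies $\mathcal E_n\le E_*$ once $n_0$ is large and $\nu$ is small.

Fix such an $n_0$. Decrease $\nu_0$ so that (24) gives $\mathcal E_n\le E_*$ for $n\le n_0$. Both inductions close. ∎

## 6. The Lagrangian solution

From now on $\nu\le\nu_0$ is fixed, and constants may depend on it.

**Existence.** By Proposition 5 and Lemma 1, the function $\tau$ of the delayed system has a first zero $T_\varepsilon$, with $|T_\varepsilon-\bar T|\le t_*$. At that time $b$ vanishes at a point of $\overline Q$. Before that time,
$$\tau(t)\ge\min\big(\tau_0,\,0.9(T_\varepsilon-t)\big).$$
On $[0,T_\varepsilon]$ the solutions are bounded in $\mathcal C$, and $|\partial_t\nabla^nu|\le C_nm$.

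By Arzelà–Ascoli, along a sequence $\varepsilon\to0$ we have $T_\varepsilon\to T$, and the solutions converge locally, with all $z$-derivatives, to a solution of (2)–(3) on $[0,T]$. The limit has $X,u\in\mathcal C$ and satisfies (G). By the equations, it is $C^\infty$ on $[0,T]\times\{\eta>0\}$. It has $\tau>0$ for $t<T$, and $b(T,\cdot)$ has a zero. The bound $W_n|\nabla^nx|\le Cn^8$ becomes
$$|\nabla^nx(t)|\le C^{n}(n!)^{3/2}\Big(T-t+\frac1n\Big)^{-3n/2}\qquad(n\ge1).\tag{31}$$
So $x$ is Gevrey-$3/2$ before time $T$, and Gevrey-3 at time $T$.

In the notation of Lemma 1, $h'(T,\cdot)\ge0$ is strictly convex and positive at both endpoints. It therefore has exactly one zero $\xi_*$, and there $h''=0<h'''$. The only stationary point is $z_*=(\xi_*,\gamma(T,\xi_*))$.

**Uniqueness.** The solution is unique among solutions of (2)–(3) that satisfy, on compact subintervals of $[0,T)$,
$$u\in\mathcal C,\qquad|\nabla^nX|\le C^{n+1}(n!)^{3/2}.$$
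Take two such solutions, and put $f=u-\tilde u$ and $Y=X-\tilde X$. Then
$$f_t=\nu D\big(Df+O(|\nabla Y|)\big)+O(m|\nabla Y|)+O(|Y|).$$
Use the norm of $L^2(e^{-2\eta}d\xi\,d\eta)$. The energy estimate and (9) give
$$\frac d{dt}\|f\|^2\le C\big(\|f\|^2+\|Y\|^2+\|\nabla Y\|^2\big).$$

The function $e^{-\eta}\phi^{1/2}Y$ has Gevrey-$3/2$ bounds in $L^2(dz)$. Splitting its Fourier transform at frequency $Cn^{3/2}$ gives $\|\nabla Y\|\le Cn^{3/2}\|Y\|+Ce^{-n}$ for every $n\ge1$. Since $Y_t=f$, the quantity $E=\|f\|^2+n^2\|Y\|^2$ satisfies
$$\dot E\le CnE+Ce^{-2n},\qquad E(0)=0.$$
Letting $n\to\infty$ gives $f=Y=0$ on $[0,1/C]$. Iterating proves uniqueness.

## 7. The Eulerian solution and its singularity

### Reconstruction

By (G), after decreasing $\delta_0$ if necessary, there are $0<\eta_1<\eta_2$ with $\frac12\le x_\xi\le2$ outside $\eta_1\le\eta\le\eta_2$. Lift $\xi$ to $\mathbb R$.

For $t<T$, each level set of $x$ is a regular curve lying in a bounded range of $\xi$. It has exactly one end at the wall and one at infinity. It has no closed component, since such a component would enclose a critical point. It is therefore a single orbit of $D$.

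Let $y$ be the travel time from the wall along this orbit. Since $D\eta=x_\xi$, this time ranges over $[0,\infty)$. The identity $Dy=1$ shows that $(\xi,\eta)\mapsto(x,y)$ is an area-preserving diffeomorphism of the open half-cylinder, under which $D=\partial_y$. Set $v=y_t$, the derivative being taken at fixed label. Area preservation gives $u_x+v_y=0$, and (3) becomes the rescaled momentum equation. This proves the Lagrangian interpretation in (i). The functions $u$ and $u_y=\omega$ are bounded by (7).

**The condition at infinity.** In Lagrangian variables, $f=u-U(t,x)$ solves $f_t=\nu D^2f-U_xf$. On $\eta\ge1$ we have $|D^2e^{\pm\eta}|\le Ce^{\pm\eta}$. Apply the maximum principle with barriers $e^{Ct}(Ce^{-\eta}+\mu e^\eta)$, and let $\mu\to0$. This gives
$$|u-U|\le Ce^{-\eta}.\tag{32}$$

**The wall.** Near the wall, write $\xi=\Xi(t,x,\eta)$. Then $y=\int_0^\eta\Xi_x\,d\eta'$. Since $X,u\in\mathcal C$, it follows that every $\partial_x^ku/y$, $\partial_x^kv/y$ and $\partial_x^ku_y$ is bounded in a strip along the wall, up to time $T$. In particular $u=v=0$ at $y=0$.

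Apply boundary regularity for the one-dimensional heat equation repeatedly to
$$u_t-\nu u_{yy}=\nu\Pi-uu_x-vu_y$$
and to its $x$-derivatives. This gives smoothness up to the wall for $0<t\le T$. For $x\ne x_*(T)$, the orbit of $D$ avoids $z_*$ at time $T$, so the reconstruction is smooth there too. This proves (iv).

### The profile

With Lagrangian smoothness established, the remaining argument follows the scheme of [4, 10].

Use the area-preserving coordinates $p=\xi-\xi_*$ and $q=\eta-\gamma(T,\xi)$. Give $p,q,s$ the weights $2,3,4$. Taylor's formula at $(T,z_*)$ gives
$$x-x_*(t)=c_1sp+c_3p^3+c_2q^2+(\text{weight}\ge7),\qquad u-u_*=-c_1p+(\text{weight}\ge3).\tag{33}$$
Here $c_3=h'''/6>0$ and $c_2=x_{\eta\eta}/2\ne0$. Also $c_1=-u_p(T,z_*)>0$, by the properties of $Q$ in Lemma 1.

Define
$$l_1=\operatorname{sgn}(c_2)\sqrt{c_1/c_3},\qquad\kappa=c_1l_1,\qquad l_2=\sqrt{\kappa/c_2},\qquad\Lambda=l_2/c_1,$$
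and write $p=l_1s^{1/2}\alpha$, $q=l_2s^{3/4}\beta$. By (33), in $C^\infty_{\rm loc}$ as $s\to0$,
$$
\frac{x-x_*(t)}{\kappa s^{3/2}}\to\alpha+\alpha^3+\beta^2,\qquad\frac{u-u_*}{\kappa s^{1/2}}\to-\alpha,\qquad\Lambda s^{-1/4}D\beta\to1+3\alpha^2.\tag{34}
$$

Let $\mathcal X$ range over a compact set, and fix a large $\beta_0$. For small $s$, the level curve $x=x_*(t)+\kappa s^{3/2}\mathcal X$ meets the box
$$\mathcal B=\{|\beta|\le\beta_0,\ |\alpha|\le2\beta_0^{2/3}\}$$
in a single arc. This arc converges smoothly to $\alpha=-\Psi(\mathcal X-\beta^2)$. Along it,
$$\Lambda^{-1}s^{1/4}\frac{dy}{d\beta}\to\frac1{1+3\Psi(\mathcal X-\beta^2)^2}.\tag{35}$$

It remains to bound the travel time outside $\mathcal B$. Consider the dyadic annuli $|p|^{1/2}+|q|^{1/3}\approx\rho$, for $\beta_0^{1/3}s^{1/4}\lesssim\rho\le\rho_0$, with $\rho_0$ small. Rescale $(p,q)$ by $(\rho^2,\rho^3)$ and $x-x_*$ by $\rho^6$. By (33), the rescaled function is
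$$c_3p^3+c_2q^2+O(\rho+s\rho^{-4})$$
in every $C^k$. Its gradient is therefore bounded below on the unit annulus, and $D$ is $\rho$ times its Hamiltonian field.

Each annulus is thus covered by a bounded number of flow boxes, of uniform rescaled size, each meeting a level curve in at most one arc. The time to cross one box is a smooth function of the level $x$, with $k$-th derivative $O(\rho^{-1-6k})$. The rest of $\{\eta\le\eta_2\}$ contributes $O(1)$ with all derivatives, because $b\ne0$ there and the level curves are graphs near the wall.

Let $y_{\rm in}$ be the height at which the curve enters $\mathcal B$. Summing over $\rho$ gives
$$\big|\partial_{\mathcal X}^k(s^{1/4}y_{\rm in})\big|\le C_k\big(s^{1/4}+\beta_0^{-1/3}\big).\tag{36}$$
The same bound holds for the travel time from the exit of $\mathcal B$ to $\eta=\eta_2$.

Let $s\to0$ and then $\beta_0\to\infty$. By (35) and (36), $\Lambda^{-1}s^{1/4}y$ converges, in $C^\infty_{\rm loc}$ as a function of $(\mathcal X,\beta)$, to the integral defining $\mathcal Y$. That integral has positive $\beta$-derivative, so the inverse maps also converge. With (34), this proves (ii).

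The particle $z_*$ corresponds to $\alpha=\beta=0$, that is, to $(\mathcal X,\mathcal Y)=(0,H(0)/2)$ in the limit. There $\Theta_{\mathcal X}=-1$. Also $\omega(T,z_*)=0$, because $b(T,z_*)=0$. This proves the first part of (iii).

For the displacement integral, $u\to u_*$ uniformly on $\mathcal B$, so (35) determines the contribution of $\mathcal B$. By (32) and (36), the rest of the curve contributes $O(1+\beta_0^{-1/3}s^{-1/4})$. This gives the stated limit. It is nonzero for $Q$, $\delta_0$ and $\nu$ small, because $u_*$ is then close to $\bar u(z_0)\ne0$, while the rescaled outer flow is $O(\nu)$.

Undoing the rescaling changes only the values of $T,u_*,\kappa,\Lambda$. This proves (i)–(iv).

## 8. Genericity

The derivative $\bar u_x$ is small near the wall and near infinity, locally uniformly in $\bar u\in\mathcal G$. Openness therefore follows from compactness and the implicit function theorem.

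For density, we use perturbations $f(x)\chi(y)$, where $f$ is a trigonometric polynomial and $\chi\in C_c^\infty(0,\infty)$ is of Gevrey class $5/4$. These belong to $\mathcal G$.

We may assume $\bar u\not\equiv0$, so it has an interior extremum. After a small perturbation, that point satisfies $\bar u_y=0$, $\bar u_{yy}\ne0$ and $\bar u_x<0$. For all nearby functions, the minimum of $\bar u_x$ on $Z$ is then negative and is attained in a fixed strip $S=\mathbb T\times[y_1,y_2]$, with $y_1>0$. Take $\chi=1$ near $[y_1,y_2]$, and make the following successively smaller perturbations.

1. Add $\mu y\chi(y)$, with $\mu$ chosen by Sard's theorem so that $\nabla\bar u_y\ne0$ on $Z\cap S$. At a minimiser we then have $\bar u_{xx}\bar u_{yy}=\bar u_{xy}^2$, which forces $\bar u_{yy}\ne0$.
2. Pick a minimiser $(x_0,y_0)$, and add $-\mu\sin(x-x_0)\chi(y)$ with $\mu>0$. This does not change $Z$ near $S$. All minimisers now lie on $x=x_0$ and are nondegenerate, so there are finitely many.
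3. Repeat the last perturbation with a cutoff equal to $1$ near $y_0$ and to $0$ near the other minimisers. The minimiser becomes unique.
4. Add $\mu\chi(y)$ to ensure $\bar u(x_0,y_0)\ne0$.

The resulting function is nondegenerate. This completes the proof of the Theorem. ∎

## References

1. L. L. van Dommelen, S. F. Shen, *The spontaneous generation of the singularity in a separating laminar boundary layer*, J. Comput. Phys. 38 (1980).
2. L. L. van Dommelen, S. F. Shen, *The genesis of separation*, in Numerical and Physical Aspects of Aerodynamic Flows, Springer, 1982.
3. J. W. Elliott, F. T. Smith, S. J. Cowley, *Breakdown of boundary layers*, Geophys. Astrophys. Fluid Dyn. 25 (1983).
4. L. L. van Dommelen, S. J. Cowley, *On the Lagrangian description of unsteady boundary-layer separation. Part 1*, J. Fluid Mech. 210 (1990).
5. K. W. Cassel, F. T. Smith, J. D. A. Walker, *The onset of instability in unsteady boundary-layer separation*, J. Fluid Mech. 315 (1996).
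6. W. E, B. Engquist, *Blowup of solutions of the unsteady Prandtl's equation*, Comm. Pure Appl. Math. 50 (1997).
7. I. Kukavica, V. Vicol, F. Wang, *The van Dommelen and Shen singularity in the Prandtl equations*, Adv. Math. 307 (2017).
8. C. Collot, T.-E. Ghoul, N. Masmoudi, *Singularity formation for Burgers equation with transverse viscosity*, arXiv:1803.07826.
9. C. Collot, T.-E. Ghoul, S. Ibrahim, N. Masmoudi, *On singularity formation for the two-dimensional unsteady Prandtl system around the axis*, J. Eur. Math. Soc. 24 (2022); arXiv:1808.05967.
10. C. Collot, T.-E. Ghoul, N. Masmoudi, *Singularities and unsteady separation for the inviscid two-dimensional Prandtl system*, Arch. Ration. Mech. Anal. 240 (2021); arXiv:1903.08244.
11. C. Collot, S. Ibrahim, L. Qian, *Near-blowup asymptotic analysis and analytical extension for the inviscid primitive equations*, arXiv:2610.28403.
12. A.-L. Dalibard, N. Masmoudi, *Separation for the stationary Prandtl equation*, Publ. Math. IHÉS 130 (2019).
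13. K. G. Duong, T.-E. Ghoul, S. Iyer, Y. Maekawa, *Boundary-layer separation beyond the square-root law*, arXiv:2610.01689.
14. D. Gérard-Varet, E. Dormy, *On the ill-posedness of the Prandtl equation*, J. Amer. Math. Soc. 23 (2010).
15. H. Dietert, D. Gérard-Varet, *Well-posedness of the Prandtl equations without any structural assumption*, Ann. PDE 5 (2019).
16. N. Masmoudi, F. Rousset, *Uniform regularity for the Navier–Stokes equation with Navier boundary condition*, Arch. Ration. Mech. Anal. 203 (2012).
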